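\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[in]{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bA}{\mathbb{A}}\newcommand{\bP}{\mathbb{P}}\newcommand{\bG}{\mathbb{G}}
\newcommand{\bZ}{\mathbf{Z}}\newcommand{\bN}{\mathbf{N}}\newcommand{\bF}{\mathbf{F}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fE}{\mathfrak{E}}\newcommand{\fm}{\mathfrak{m}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ra}{\rightarrow}\newcommand{\ov}{\overline}\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Bl}{Bl}
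\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Tor}{Tor}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\newtheorem{Q}[subsection]{Question}
\newtheoremstyle{para}{11pt}{3pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{~#3.}}
\theoremstyle{para}
\newtheorem{pp}[subsection]{}
\numberwithin{equation}{subsection}
\setlist[enumerate]{label={\upshape(\alph*)}}
\begin{document}

\title{THE GROTHENDIECK--SERRE CONJECTURE AND PURITY THROUGH VALUATION RINGS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group scheme over a regular semilocal domain $R$, possibly ramified, with fraction field $K$. We show that $H^1(R,G)\ra H^1(K,G)$ is injective. When the residue fields of $R$ are infinite, we also determine the image: it consists of the classes that are unramified in codimension one, as Colliot-Th\'el\`ene and Sansuc asked. Both statements are transported from valuation rings by a substitute for the resolution of singularities: every modification of a regular affine scheme with infinite residue fields is dominated by a tower of derived blow-ups in two equations. We build the towers from key polynomials. We then descend torsors along a tower by deforming one step at a time to a blow-up of smooth schemes.
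\end{abstract}

\maketitle
\tableofcontents

\section{The Grothendieck--Serre conjecture and the purity question}

Two classical problems concern the restriction of torsors from a regular local ring to its fraction field. The first, due to Serre and Grothendieck, is about the fibers of the restriction map. The second, raised by Colliot-Th\'el\`ene and Sansuc \cite[Question~6.4]{CTS79}, is about its image.

\begin{conj}[Grothendieck--Serre]\label{GS}
If $R$ is a regular local ring and $G$ is a reductive $R$-group scheme, then $H^1(R,G)\ra H^1(\Frac R,G)$ is injective.
\end{conj}

\begin{Q}[Purity]\label{pur}
In the same setting, does a class in $H^1(\Frac R,G)$ come from $R$ as soon as it comes from $R_\fp$ for every prime $\fp$ of height one?
\end{Q}

Conjecture \ref{GS} holds for rings containing a field by Fedorov--Panin and Panin \cite{FP15,Pan20}. After the partial results \cite{Ces22,GL23,CF23}, Liu \cite{Liu26} proved it for all unramified rings. For ramified rings, the known cases include tori, dimension one \cite{Guo22}, and quasi-split groups in dimension two \cite{Guo26}. Less is known about Question \ref{pur}, even over a field. The answer is positive in dimension two and for tori \cite{CTS79}, and for certain groups in equal characteristic, such as orthogonal groups and $G_2$ \cite{Pan09,CP07}. A Nisnevich-local form over fields is in \cite{EKW22}, while the global analogue is false \cite{AW15}.

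Our starting point is the theorem of Guo \cite[Thm.~1.3]{Guo24} that $H^1(V,G)\ra H^1(\Frac V,G)$ is injective for every valuation ring $V$. It allows one to intersect the sets $H^1(V,G)$ for all valuation rings of a field. Our main result computes this intersection.

\begin{thm}\label{main}
Let $G$ be a reductive group scheme over a regular semilocal domain $R$ with fraction field $K$.
\begin{enumerate}
\item The map $H^1(R,G)\ra H^1(K,G)$ is injective.
\item If the residue fields of $R$ are infinite, then, inside $H^1(K,G)$,
\[
H^1(R,G)\ =\bigcap_{R\subset V\subset K}H^1(V,G)\ =\bigcap_{\operatorname{ht}\fp=1}H^1(R_\fp,G),
\]
where $V$ ranges over the valuation rings of $K$ that contain $R$.
\end{enumerate}
\end{thm}

There is no restriction on the group, the dimension or the ramification. We have not been able to remove the hypothesis on the residue fields in (b). Without it, (b) only shows that an unramified class extends to the ring $R(x)$ obtained by inverting the primitive polynomials of $R[x]$.

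In \cite{Guo24}, the case of valuation rings is predicted from the regular case by local uniformization. We travel in the opposite direction, and the following unconditional statement replaces desingularization. Towers and modifications are defined in \S\ref{s:towers}. A tower is a composite of derived blow-ups in two equations.

\begin{thm}\label{towers}
Let $R$ be a regular domain whose residue fields are infinite. Every modification of $\Spec R$ with nowhere dense support is dominated by a tower.
\end{thm}

The link with torsors is the next theorem. Its hypothesis is trivially true for valuation rings, so it extends Guo's theorem to a class of rings that also contains the regular ones.

\begin{thm}\label{criterion}
Let $R$ be a normal semilocal domain such that every modification of $\Spec R(x)$ with nowhere dense support is dominated by a tower. Then Theorem~{\upshape\ref{main}~(a)} holds for $R$. If the residue fields of $R$ are infinite, so does the first equality in Theorem~{\upshape\ref{main}~(b)}.
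\end{thm}

Theorem \ref{towers} occupies \S\S\ref{s:towers}--\ref{s:ramified}. In \S\ref{s:line} we make the polynomials on a line comparable with one another, in order of increasing degree. Each stage turns out to be a Tor-independent pullback of toric blow-ups. The computation is modelled on MacLane's key polynomials \cite{Mac36} and on the degree filtration in \cite[\S2]{Mil70}. It lets us extend towers across closed subsets (\S\ref{s:extend}) and eliminate the variables of a smooth algebra one by one (\S\ref{s:valuative}). A ramified ring has coordinates only modulo a power of a parameter. In \S\ref{s:ramified} we improve this precision repeatedly, using the results of Gabber--Ramero \cite{GR03} on cotangent complexes of valuation rings.

Torsors appear in \S\ref{s:smooth}, at first over smooth schemes. There we combine Lindel's trick \cite{Lin81}, the regluing of torsors on $\bP^1$ from \cite{FP15}, the use of purity in codimension two from \cite{CF23}, and the dilation and graph constructions of \cite{Liu26}. Modifying a bundle on a blow-up until it descends is an idea of Gabber \cite{Gab81}. In \S\ref{s:descent} we descend along arbitrary towers, and in \S\ref{s:proof} we conclude.

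\begin{pp}[Notation and conventions]
Cohomology is \'etale. Schemes are quasi-compact and quasi-separated, and closed subsets have quasi-compact complements. Rings are ordinary, but schemes may be derived. Fiber products, zero loci and finite presentation of schemes are meant in the derived sense, so the usual limit arguments apply.

A \emph{generic extension} of a scheme $M$ is an open of some $\bA^N_M$ that surjects onto $M$. We write $S(t)$ for the localization of $S[t_1,t_2,\dots]$ at the primitive polynomials; line bundles on it are trivial. An algebra is \emph{linear} if it has the form $S[t_1,\dots,t_n][1/h]$, and \emph{ind-linear} if it is a filtered colimit of linear algebras.

When an element $c$ is fixed, ``torsion-free'' means $c$-torsion-free and completions are $c$-adic unless stated otherwise. An ideal is \emph{admissible} if it is finitely generated and contains a power of $c$. A torsion-free ring is \emph{valuative} if its admissible ideals are invertible (see Appendix \ref{apdx}).
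\end{pp}

\section{Towers of derived blow-ups}\label{s:towers}

This section sets up the language for Theorem \ref{towers}. Line bundles need not extend from an open of a singular scheme, so we keep track of those that a tower uses.

\begin{pp}[Towers]\label{def-tower}
Let $a,b$ be sections of line bundles $L,L'$ on $Y$. In the $\bP^1$-bundle of lines of $L\oplus L'$, let $D(a,b)$ be the zero locus of the linear form $\ell$ expressing that the line contains $(a,b)$. Locally it is a base change of the blow-up of the origin of $\bA^2$, so the derived pushforward of its structure sheaf is $\cO_Y$. We call $D(a,b)\ra Y$ a \emph{step}, $V(a,b)$ its \emph{center}, and the projective lines over the points of the center its \emph{teeth}. A \emph{tower} is a finite composite of steps.

A \emph{marking} of $Y$ is a subgroup of its Picard group; affine schemes carry the trivial marking. A step inherits a marking by adding $\cO(1)$. A tower is \emph{marked} if the bundles $L,L'$ of each step are marked.

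Finitely many monomial ideals of $\bZ[x_1,\dots,x_r]$ become invertible after a sequence of blow-ups of toric strata of codimension two \cite{Gow05}. The pullback of this sequence along $r$ sections of marked bundles is a marked tower, on which the given ideals define marked bundles. We call it a \emph{toric tower}.
\end{pp}

\begin{pp}[Modifications]
A \emph{modification with support in} a closed $H\subset Y$ is a proper, finitely presented $Z\ra Y$ that is an isomorphism off $H$. It is \emph{solvable} if there are a tower $T\ra Y$, marked over $Y\setminus H$, and a $Y$-morphism $T\ra Z$.
\end{pp}

\begin{lemma}\label{local}
Let $h$ be a section of a marked bundle. If $Z$ is solvable over $Y_h$, then it is solvable over $Y\setminus(H\cap V(h))$.
\end{lemma}
\begin{proof}
A marked tower over $Y_h\setminus H$ extends to a marked tower over $Y\setminus H$: at each step, $(h^ka,h^kb)$ extends for large $k$. Glue this with the given tower. The maps to $Z$ glue because $Z=Y$ off $H$.
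\end{proof}

\begin{pp}[Tight blow-ups]
A scheme $Y$ with a section $c$ of a line bundle is \emph{tight} if the zero locus of $c$ is classical. Equivalently, $\pi_0\cO$ is torsion-free and $\cO=\pi_0\cO\times_{\pi_0\cO[1/c]}\cO[1/c]$. Morphisms from $Y$, line bundles and sections are then given by compatible data on the classical truncation and on $Y[1/c]$.

Let $F$ be closed in any $Y$. Blow up a finitely generated ideal of $\pi_0\cO_Y$ with zero set $F$, and glue the result to $Y\setminus F$ by the above formula. We call this tight scheme an \emph{$F$-blow-up}. By \cite[081T]{SP}, a section over $Y\setminus F$ of a proper $Y$-scheme extends to some $F$-blow-up. So does a line bundle with a section.
\end{pp}

\begin{lemma}\label{approx}
If $Y$ has an ample line bundle, then every $F$-blow-up $Y'$ is a cofiltered limit, with affine transition maps, of projective modifications with support in $F$.
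\end{lemma}
\begin{proof}
Generate the ideal by sections of a power of the ample bundle. Pulling back the blow-up of the origin of an affine space along them gives a modification $Y_1$ and a closed immersion $Y'\ra Y_1$. The fiber of $\cO_{Y_1}\ra\cO_{Y'}$ is connective and supported over $F$. Hence its homotopy sheaves are generated by maps from shifted and twisted Koszul complexes on powers of these sections. Coning off finitely many such maps gives another modification receiving $Y'$. Iterating this yields the claim.
\end{proof}

\section{Models of a line}\label{s:line}

Our aim here is Proposition \ref{toric-step}, which builds the Riemann--Zariski space of a line out of toric blow-ups. We need it for two kinds of lines and treat them together.

\begin{pp}[Setup]\label{setup}
We consider the following situations.

(P) The scheme $Y$ is tight with an ample bundle $L$, and $X\ra Y$ is the projectivization of a bundle of rank two. A \emph{base point} $v$ is a point over $V(c)$ of the limit of the $V(c)$-blow-ups of $Y$. Its local ring modulo $\bigcap_n(c^n)$ is a valuation ring $V$, whose fraction field is a residue field of $Y[1/c]$. For an affine coordinate $y$ we put $B^\circ=V[y]$, and we give $B=B^\circ[1/c]$ the trivial norm. A \emph{form of degree $n$} is a global section of some $\cO(n)\otimes L^m$.

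(T) We have $X=\Spec\Sigma$ for a \emph{twisted line} $\Sigma$. This is a countable torsion-free ring with $\Sigma/c^2=(\cV/c^2)[y]$ for a valuative ring $\cV$. After adjoining variables and localizing, we assume that $\cV=\cV_0(t)$ and that $c$ lies in the Jacobson radical of $\Sigma$. A \emph{base point} $v$ is a point of $\Spec\cV/c$; it gives a valuation ring $V$ as before. Invert in $\Sigma$ the lifts of the elements of $\cV/c^2$ outside $v$, and let $B^\circ$ be the completion. Lifts of divisors of $c$ divide $c$. Thus every nonzero element of $B^\circ$ is a product of such lifts and an element that is primitive modulo $c$, and the rank one absolute value of $V$ gives a Gauss norm on $B=B^\circ[1/c]$.

In both cases the norm is multiplicative and the residue ring of the unit ball is a polynomial ring in $y$ over a field. The \emph{degree} of a nonzero element is that of its rescaled reduction. The units of $B$ are the elements of degree $0$. The ring $B^\circ$ contains all elements of norm $<1$ and is generated by $y$ and by units of $B$. For $P\neq0$, every $F\in B$ can be written as
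\begin{equation}\label{division}
F=F'P+r,\qquad \|F'P\|\le\|F\|,\qquad r=0\ \text{ or }\ \deg r<\deg P.
\end{equation}
In case (T), normalize $P$ and choose a divisor $\varpi$ of $c$ of norm $<1$ modulo which the leading coefficient of $P$ is invertible in the unit ball. Divide modulo $\varpi$, and iterate as long as the remainder is divisible by $\varpi$. In case (T), a \emph{form of degree $n$} is an element of $\Sigma$ that is zero or of degree $\le n$ at every base point.
\end{pp}

\begin{pp}[The models $X_\alpha$]
For a set of forms, consider the ideals obtained by sums and products from the $(q,c^N)$, with $q$ in the set. Take the limit of their tight blow-ups. The forms of degree $0$ give a model $X_0$. It is $X$ in case (T), and in case (P) it is the base change of $X$ to the limit of the $V(c)$-blow-ups of $Y$. Adding the other forms one at a time, well-ordered by increasing degree, gives models $X_\alpha$ and finally $X_\infty$.

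Fix $\alpha$, and let $P$ be the next form, of degree $n$. The ideals defining $X_\alpha$ generate a lattice-ordered group $\Gamma$ of invertible fractional ideals, with positive cone $\Gamma^+$. The set $\fE$ of those $e\in\Gamma$ that contain $P$ is stable under intersection. We put
\[
\textstyle\Lambda=\bigcup_{e\in\fE}\bigl(\Gamma^+\times(P/e)^{\bN}\bigr)\subset\Gamma\times P^{\bZ}.
\]
By \cite{EHS80}, $\Gamma^+$ is a filtered colimit of monoids $\bN^r$, hence so is $\Lambda$. Each element of $\Lambda$ gives a section of a line bundle on $X_\alpha$. So we may pull back equivariant objects from $\Spec\bZ[\Lambda]$, by working on the torsor that trivializes these bundles.

Let $x\in X_\alpha$ lie over $v$. Let $O$ be the corresponding local ring of the analogous model of $\Spec B^\circ$. It is torsion-free and agrees with $\cO_{X_\alpha,x}$ modulo each $c^N$. An element of $B$ is \emph{old} if it has degree $<n$ or comes from an earlier form. A \emph{monomial} is a product of old elements.
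\end{pp}

\begin{lemma}\label{witness}
For old $q$, the ideal $(q,c^N)$ agrees over $v$ with an element of $\Gamma$. Moreover, suppose that
\[
m_0P=s_1m_1+\dots+s_rm_r
\]
with $s_i\in B^\circ$, monomials $m_i$, and $m_0\in O[1/c]^\times$. In case {\upshape(P)}, suppose also that $\deg s_im_i\le\deg m_0+n$. Then each $(m_1/m_0,\dots,m_r/m_0,c^N)O$ is the stalk of an element of $\fE$.
\end{lemma}
\begin{proof}
(P) Every polynomial over $\Frac V$ is a scalar multiple of the value of a form of the same degree, and scalars are ratios of forms of degree $0$. This gives the first claim. For the second, homogenize the relation, absorb the coefficients of the $s_i$ into the $m_i$, and clear denominators. We get an inclusion of ideal sheaves $(m_0P)\subset\sum(m_i)$ on $X$, in which extra terms $m_i$ of degree $0$ that vanish in $V$ account for the error. For large $N'$, the ideal $(m_1,m_2,\dots,c^{N'})(m_0,c^{N'})^{-1}+(c^N)$ is the desired one.

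(T) Units of $B$ generate elements of $\Gamma$ over $v$. So, by approximation, we may assume that $q\in\Sigma$ has norm $1$ and degree $d<n$ at $v$. Let $b\in\cV$ generate the ideal of $c$ and all coefficients of $q$ modulo $c$. Let $a$ do the same for the coefficients of degree $>d$, and let $\epsilon$ lift $a/b$. For a variable $t_i$ that does not occur in these data, consider $cq+t_i\epsilon^{N'}$. At a base point where $\|\epsilon\|<1$, both $q$ and this element have degree $\le d$. Where $\|\epsilon\|=1$, it has degree $0$. It is therefore a form of degree $d$, and it tends to $cq$ at $v$ as $N'$ grows.

For the second claim, the formula used in (P) gives an $e\in\Gamma$ that contains $P$ over $v$. By quasi-compactness, $\sigma^kP\in e$ for some $k$ and some lift $\sigma$ of a divisor of $c$ that is a unit at $v$. Then $\sigma^{-k}e\in\fE$.
\end{proof}

\begin{lemma}\label{key}
For $\fq=\bigcup_{e\in\fE}Pe^{-1}O$, one of the following holds:
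\begin{enumerate}
\item $\fq=O$;
\item every $c^NO$ is the stalk of an element of $\fE$;
\item $P$ is irreducible of degree $n$ in $B$, the nonzero old elements are units in $O[1/c]$, and we have $O\subset B_{(P)}$ and $\fq=O\cap PB_{(P)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that (a) and (b) fail. By Lemma \ref{witness}, an old element is a unit in $O[1/c]$ or lies in $\fp=\bigcap c^NO$. A relation $P=m+sm'$ with monomials $m$ and $m'\in\fp$, possibly zero, would give (a) or (b). Hence $P$ is irreducible of degree $n$ and, by \eqref{division}, no nonzero old element lies in $\fp$. The nonzero old elements generate a group $\mathsf M\subset(\Frac B)^\times$. It is totally preordered by divisibility in $O$, and $O$ is a localization of $B^\circ[\mathsf M\cap O]$. For a relation as in Lemma \ref{witness} we get
\begin{equation}\label{rule}
m_0P\in(m_1,\dots,m_r)\fq,\qquad\text{and}\qquad\fq\subset\fm_O.
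\end{equation}
Let $\mathsf N$ be the set of nonzero elements of degree $<n$, and put $\fq'=\fq\cap PB_{(P)}$.

\emph{Step 1: if $g\in\mathsf N$ and $F\in PB$ has $\|F\|<\|g\|$, then $F\in g\fq'$.} Write $y^{n-\deg g}g=\lambda P+r$ with $\lambda$ a unit. By \eqref{rule} we have $r\in gO$ and $\lambda P\in g\fq'$. Finally, $F/\lambda P\in B^\circ$.

\emph{Step 2: $\mathsf M\subset\mathsf N\cdot(1+\fq')$.} For $g,g'\in\mathsf N$, two divisions give
\[
gg'=r+qP+FP^2,\qquad r\in\mathsf N,\quad q\in\mathsf N\cup\{0\},\quad\|FP^2\|<\|gg'\|.
\]
Substitute for the two factors $P$ the relations of Step 1 for $g$ and $g'$. This shows that $FP^2$ lies in $gg'\fq$ and is a $B^\circ$-combination of monomials that lie in $gg'O$. By \eqref{rule}, $qP\in(gg',r)\fq$, so $gg'/r\in1+\fq'$. Likewise, an old element $\lambda P+r$ of degree $n$ lies in $r(1+\fq')$. By Step 1, two elements of $\mathsf N$ that are congruent modulo $P$ have ratio in $1+\fq'$. Since $B/P$ is a field, this takes care of inverses.

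\emph{Step 3.} Let $g,g'\in\mathsf N\cap O$ with $\|g\|\ge\|g'\|$. Then $g+g'$ differs from an element of $\mathsf N\cup\{0\}$ by a multiple of $P$ of norm $<\|g\|$. So by Steps 1 and 2, the set $((\mathsf N\cup\{0\})\cap O)+\fq'$ is a subring of $O$. It contains $\mathsf M\cap O$ and $y$; for $n=1$, use the relation of Step 1 with $g=1$. Thus $O$ is a localization of this subring, which meets $PB_{(P)}$ in $\fq'\subset\fm_O$. This gives (c).
\end{proof}

\begin{prop}\label{toric-step}
Let $I$ range over the finitely generated ideals of $\Lambda$ that meet $\Gamma^+$.
\begin{enumerate}
\item The model $X_{\alpha+1}$ is the limit of the derived pullbacks to $X_\alpha$ of the $\Bl_I\Spec\bZ[\Lambda]$.
\item The residue field extensions of $X_{\alpha+1}\ra X_\alpha$ have transcendence degree $\le1$. Where it is $1$, the local ring of $X_{\alpha+1}$ is valuative.
\item All local rings of $X_\infty$ are valuative.
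\end{enumerate}
\end{prop}
\begin{proof}
(a) Up to invertible factors, the images of the $I$ are the ideals that define $X_{\alpha+1}$. So it suffices to show that $O$ and $\bZ[\Lambda]/I$ are Tor-independent over $\bZ[\Lambda]$. Invert the elements of $\Gamma^+$ that are units in $O$, so that $\Gamma$ becomes totally preordered. Let $J$ be the ideal generated by the $P/e$, and filter $\bZ[\Lambda]/I$ by the powers $J^k$. Stop at a $k$ that exceeds the $P$-degrees of the generators of $I$. The last piece is a filtered colimit of modules $\bZ[\Lambda]/\gamma$, and the others are filtered colimits of modules $\bZ[\Lambda]/(J,\gamma)$, with $\gamma\in\Gamma^+$. The former are Tor-independent of the torsion-free $O$. For the latter we use Lemma \ref{key}. In case (a) they vanish at our point, and in case (b) we have $J\subset(\gamma)$. In case (c), each $P/e$ is a nonzerodivisor and $O/\fq$ is torsion-free.

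(b) In cases (a) and (b) of Lemma \ref{key} the fiber is trivial. In case (c), let $O'$ be a local ring over $O$. Its residue field is generated by its units of the form $mP^k$ with $m\in\mathsf M$, and hence by one of them, with $k>0$ minimal. Suppose that this generator is transcendental. By \eqref{division}, each $F\in B$ is a finite sum $\sum q_iP^i$ with $q_i\in\mathsf N\cup\{0\}$. The terms are comparable in $O'$, and by transcendence the largest ones do not cancel. So $F$ is a unit times one of its terms, and $O'$ is a valuation ring.

(c) By Lemma \ref{witness}, on $X_\infty$ the ideals $(F,c^N)$ with $F\in B$ are principal and comparable.
\end{proof}

\section{Extending towers}\label{s:extend}

We draw two consequences from case (P). A tower extends across a closed subset at the price of a modification supported there, and Theorem \ref{towers} has an analogue over valuative rings.

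\begin{cor}\label{curve}
In case {\upshape(P)}, let $Z$ be a finitely presented $X$-scheme that receives a map from a $V(c)$-blow-up of $X$. There are a $V(c)$-blow-up $Y'$ of $Y$ and a tower over $X_{Y'}$, with centers over $V(c)$, that maps to $Z$. The tower is marked for the marking generated by $\cO(1)$, $L$ and the invertible admissible ideals. Finitely many line bundles on $Z$ that become marked on $X_\infty$ can be made marked on the tower.
\end{cor}
\begin{proof}
The map to $Z$ is defined on some $X_\alpha$, and we induct on $\alpha$. The initial and limit cases follow from finite presentation. If $X_{\alpha+1}$ maps to $Z$, then by Proposition \ref{toric-step} (a) so does a toric tower over $X_\alpha$. Its variables are one $P/e$ and some elements of $\Gamma^+$, so its centers lie over $V(c)$. The tower and its map descend to a finitely presented $X$-scheme that receives $X_\alpha$, to which the induction hypothesis applies.
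\end{proof}

\begin{prop}\label{extend}
Let $Y$ have an ample marked bundle, and let $F\subset H\subset Y$ be closed. Let $Z$ be a modification with support in $H$ that is solvable over $Y\setminus F$. Then $Z$ is solvable over some modification $Z_1\ra Y$ with support in $F$. In particular, $Z$ is solvable over every $Y$-scheme over which $Z_1$ is.
\end{prop}
\begin{proof}
By Lemma \ref{approx}, it suffices to extend the given tower and its map to $Z$ over an $F$-blow-up. We allow the insertion of steps whose centers lie over $F$ and whose bundles are marked off $F$. Induct on the number of steps; with no step, we are extending a section. After an $F$-blow-up, $Y$ is tight with $F=V(c)$, and the first step extends to $D=V(\ell)\subset X$. The induction hypothesis over $D$ gives a modification $D'\ra D$, with support over $F$, to which the remaining steps and the map extend. It remains to find an extension of the first step that maps to $D'$.

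Choose a $V(c)$-blow-up $C\ra X$ in which the classical closure of $D[1/c]$ maps to $D'$. Let $C_N$ be the tight scheme obtained from $C$ by adjoining $\ell/c^N$, and let $D_N\subset C_N$ be the zero locus of $\ell/c^N$. The limit of the $D_N$ is tight, equals $D$ off $F$, and has the above closure as its truncation. So it maps to $D'$, and hence so does some $D_N$.

After a further $F$-blow-up, the coefficients $a,b$ of $\ell$ together with $c^N$ generate an invertible ideal $\gamma$. With a new homogeneous coordinate $w$, the equation $\ell/\gamma=(c^N/\gamma)w$ defines a $\bP^1$-bundle $X'$ that equals $X$ off $F$. The locus $w=0$ is the step $D^\circ=D(a/\gamma,b/\gamma)$. Let $C'$ be a $V(c)$-blow-up of $X'$ that dominates $C$. Near $w=0$ the projection $X'\dashrightarrow X$ is defined and $\ell=c^Nw$. Therefore $D^\circ\times_{X'}C'$ maps to $D_N$, and so to $D'$. By Lemma \ref{approx} we may replace $C'$ here by a modification of $X'$. Dominate it by a tower using Corollary \ref{curve}, and restrict this tower to $D^\circ$.
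\end{proof}

\begin{pp}[Good rings]\label{good}
Let $S$ be torsion-free. A modification of $\Spec S$ with support in $V(c)$ is \emph{generically solvable along} $\Theta\subset V(c)$ if it is solvable over some $S[t_1,\dots,t_N][1/h]$, where $h$ has nonzero image over each point of $\Theta$. We omit $\Theta$ when it is $V(c)$. The ring $S$ is \emph{good} if all these modifications are generically solvable. Filtered colimits of good rings are good.

Generic solvability descends along $S\ra S(t)$ and along localization at $1+cS$. By specialization, it also descends along filtered colimits of Laurent polynomial algebras. If $S$ is local with an infinite residue field, then generic solvability implies solvability.
\end{pp}

\begin{prop}\label{linear}
Every ind-linear algebra over a valuative ring $\cV$ is good.
\end{prop}
\begin{proof}
It suffices to treat an open of $(\bP^1)^n_\cV$. A modification of it is dominated by the restriction of a $V(c)$-blow-up of $(\bP^1)^n_\cV$, hence by that of a modification (Lemma \ref{approx}). Apply Corollary \ref{curve} to the $n$ factors in turn. We get a marked tower over $(\bP^1)^n_\cV$, because admissible blow-ups of $\cV$ are trivial. The marked bundles are trivial on $\bA^n_{\cV(t)}$.
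\end{proof}

\section{Passage to valuative coefficients}\label{s:valuative}

We now use case (T) to eliminate one variable from a ring. It is essential that the variable need only exist modulo an ideal. The price is a supply of new linear variables.

\begin{pp}[Frames]
Fix a prime $p$ and integers $2\le k\le m$. A \emph{frame} is a ring $A$ of one of the following types.

(I) The ring $A$ is torsion-free. We put $\ft=0$ and $A^\sharp=A$.

(II) The ring $A$ has elements $c,g$ such that $c$ and $\pi=p-c^2g$ form a regular sequence. We put $\ft=\ft_k=(c^k,\pi)$ and $A^\sharp=A[u]/(\pi-c^mu)$. The ring $A^\sharp$ is torsion-free.

We write $\ov A=A/\ft$ and require $\ov A/c$ to be countable. For a twisted line or a valuative ring, a bar denotes the ring itself in type (I) and its quotient by $c^k$ in type (II). Maps from such a ring to $\ov A$ send $c$ to a unit multiple of $c$.
\end{pp}

\begin{prop}\label{reduction}
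Let $A$ be a frame such that $\ov A$ is flat over $\ov\Sigma$, for a twisted line $\Sigma$. Suppose that $A'^\sharp$ is good for every frame $A'$ over $A$ such that $\ov{A'}$ is ind-linear over $\ov A\otimes_\Sigma\cV'$ for some countable valuative $\Sigma$-algebra $\cV'$. Then $A^\sharp$ is good.
\end{prop}
\begin{proof}
Say that a frame $A'$ over $A$ has \emph{level} $\alpha$ if $\Spec\ov{A'}$ is a cofiltered limit of opens in affine spaces over the base changes to $\ov A$ of a cofinal system of the blow-ups defining $X_\alpha$. Here base changes are classical. For an ideal $I$ with chosen generators $f_i$, put $G_I=\sum t_{I,i}f_i$ with new variables $t_{I,i}$.

\emph{Step 1: if $A'$ has level $\alpha$, and a quasi-compact $\Theta\subset\Spec A'^\sharp/c$ lies over valuative points of $X_\alpha$, then all modifications with support in $V(c)$ are generically solvable along $\Theta$.} Adjoin to $\Sigma[t]$ all $I/G_I$ for the ideals $I$ defining $X_\alpha$. This gives a pro-open of $X_\alpha\times\bA^\infty$ containing the generic points of the fibers. Let $\cV'$ be its localization at the elements that vanish at none of the generic points over the image of $\Theta$.

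Every prime of $\cV'$ specializes to one of these points. Otherwise, by quasi-compactness, it would contain finitely many elements with no common zero among these points, and their combination with new variables would be a unit. So $\cV'$ is valuative. Replace $A'$ by $A'(t)$, and invert the corresponding elements in a polynomial ring over it. We obtain a frame as in the hypothesis, and the claim follows.

\emph{Step 2: from level $\alpha$ to level $\alpha+1$.} Let $A_\alpha$ have level $\alpha$. Replace it by the localization of $A_\alpha(t)$ along $(c,\ft)$, so that the line bundles attached to $\Lambda$ are trivial on $\ov{A_\alpha}$. Write $\Lambda$ as the colimit of a sequence of free monoids. For a generator $\lambda$ of one of them, lift its section to $a_\lambda\in A_\alpha$, and consider
\[
\lambda\longmapsto v_\lambda a_\lambda+c^kz_\lambda+\pi z'_\lambda\ \in\ A_\alpha[v_\lambda^{\pm1},z_\lambda,z'_\lambda].
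\]
In type (I) omit $z$ and $z'$. Every other lift is a specialization of this one. So these rings form a sequence whose colimit $A^+$ is a $\bZ[\Lambda]$-algebra of level $\alpha$. With $I$ as in Proposition \ref{toric-step}, put
\[
A_{\alpha+1}=A^+\otimes^L_{\bZ[\Lambda]}\bZ[\Lambda][t][I/G_I\text{ for all }I].
\]
By Proposition \ref{toric-step} (a) and flatness, this is a frame of level $\alpha+1$ in type (I). In type (II), the same argument shows that its derived quotient by $(c,\pi)$ is discrete. After inverting $c$ or $\pi$, the ring $A^+$ is flat over $A_\alpha[\Lambda]$, so $A_{\alpha+1}$ is flat over $A_\alpha$. It follows that first $A_{\alpha+1}/c$ and then $A_{\alpha+1}$ are discrete. So we again have a frame of level $\alpha+1$.

\emph{Step 3: if a modification $Z$ over $A_\alpha^\sharp$, with support $H$, is generically solvable over $A_{\alpha+1}^\sharp$, then it is so over $A_\alpha^\sharp$.} By \S\ref{good} it suffices to treat $S=(A^+)^\sharp$. Let $Y_I$ be the pullback of $\Bl_I$ to $S$, marked by the factors of $I$, and let $\cY=\varprojlim Y_I$. By assumption, $Z$ is solvable over some $(Y_I\times\bA^N)_h$, where $h$ vanishes identically over no point of $\cY$ above $H$. Put $F=V(h)\times_SH$. Lemma \ref{local} and Proposition \ref{extend} give a modification $Z_1$ with support in $F$ over which $Z$ is solvable.

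Let $\Theta\subset\cY\times\bA^N$ be the quasi-compact set of points over $F$ whose image in $\bA^N_S$ is generic in its fiber. Let $\theta\in\Theta$ have images $y\in\cY$ and $s\in\Spec S$. Since $\theta$ is not generic over $y$,
\[
N\le\operatorname{trdeg}(\theta/s)\le\operatorname{trdeg}(y/s)+N-1.
\]
By Proposition \ref{toric-step} (b), the point $y$ lies over a valuative point of $X_{\alpha+1}$, and $\theta$ is algebraic over its image in $\bA^N_S$. By Step 1, $Z_1$ is solvable over some $(Y_{I'}\times\bA^{N+N'})_{h'}$, where $h'$ vanishes identically over no point of $\Theta$.

By the algebraicity, no point of $\cY\times\bA^{N+N'}$ over $F\cap V(h')$ lies over a generic point of a fiber of $\bA^{N+N'}_S$. By compactness the same holds for $Y_{I'}$ when $I'$ is large. By properness, $F\cap V(h')$ then becomes empty over a generic extension of $S$. Over this extension, $Z_1$ is solvable over $Y_{I'}$ by Lemma \ref{local}, and hence so is $Z$. The solution descends to the pullback of a monomial blow-up in finitely many variables, which a toric tower dominates. This proves the claim.

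\emph{Step 4.} Start from $A_0=A$ and take colimits at limit ordinals. By Step 1 and Proposition \ref{toric-step} (c), a given modification over $A^\sharp$ is generically solvable at the last stage. Consider the first stage at which it is so. This is not a successor by Step 3, nor a limit by finite presentation. So it is $0$.
\end{proof}

We call an algebra \emph{standard} if it is a localization of an \'etale algebra over a polynomial ring in finitely many variables.

\begin{cor}\label{smooth-red}
Let $\cV$ be a countable valuative ring.
\begin{enumerate}
\item Let $A$ be a frame with $\ov A$ standard over $\ov\cV$. Suppose that $A'^\sharp$ is good whenever $\ov A\ra\ov{A'}$ factors through an ind-linear map $\ov{\cV'}\ra\ov{A'}$, with $\cV'$ countable and valuative. Then $A^\sharp$ is good.
\item Standard algebras over $\cV$, and linear algebras over twisted lines, are good.
\end{enumerate}
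\end{cor}
\begin{proof}
For (a), apply Proposition \ref{reduction} to the variables in turn, and note that \'etale algebras over valuative rings are valuative. Part (b) follows from (a), Proposition \ref{reduction} and Proposition \ref{linear}.
\end{proof}

\section{The case of ramified rings}\label{s:ramified}

In this section we prove Theorem \ref{towers}. Corollary \ref{smooth-red} makes $c$ and $g$ constant modulo $\ft_k$. We show that this makes the equation $p=c^2g$ constant modulo $\ft_{k+1}$. After finitely many rounds the variable $u$ absorbs what is left. Since the argument involves completions, we begin with these.

\begin{pp}[Formally good rings]
A complete torsion-free ring is \emph{formally good} if all torsion-free rings with this completion are good. For a complete torsion-free $T$ and a dense subset $X\subset T$, let $T^\natural$ be the preimage of $T$ under $\bZ[c^{\pm1}][X]\ra T[1/c]$. Its completion is $T$, and $T^\natural[1/c]$ is a polynomial ring.
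\end{pp}

\begin{lemma}\label{formal}
All rings below are torsion-free.
\begin{enumerate}
\item If $S\ra S'$ is an isomorphism modulo $c$ and $S$ is good, then $S'$ is good.
\item Let $S_1$ be good, with $S_1[1/c]$ ind-linear over $\bZ[c^{\pm1}]$. Let $T\ra\wh{S_1}$ be a map of complete rings that is a filtered colimit of polynomial algebras modulo each $c^n$. Then $T$ is formally good.
\item A completed filtered colimit of formally good rings is formally good.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A modification of $S'$ is dominated by an admissible blow-up with the same support. This is the derived base change of a blow-up of $S$, and we apply Lemma \ref{approx} to the latter.

(b) Let $\wh S=T$, and let $S_2$ be the preimage of $\wh{S_1}$ in $(S\otimes_{\bZ[c]}S_1)[1/c]$. It is good by (a). So it suffices to map every finitely presented $S$-algebra that maps to $S_2$ to the localization of $S$ at $1+cS$. The map to $S_2[1/c]$ factors through some $S[1/c][x_1,\dots,x_r,1/\phi]$. We need a point at which $\phi$ is invertible and finitely many functions are integral. Rescale the $x_i$ and add a variable for $c^j/\phi$. These conditions then follow from finitely many congruences modulo some $c^n$ that are solvable in $\wh{S_1}$, hence in $S$.

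(c) Apply (b) to the colimit of the rings $T_i^\natural$, formed with $X=T_i$.
\end{proof}

\begin{pp}[Versal lifts]\label{versal}
Let $T$ be complete along an ideal generated by a finite regular sequence $\tau_j$, and let $C$ be a smooth algebra with a map to $T/(\tau)$. There is a lift $C\ra T\langle z\rangle$ to a completed polynomial ring from which every lift to a complete $T$-algebra arises by specializing $z$. For a polynomial ring, send each variable to $a+\sum\tau_jz_j$, where $a$ lifts its image. In general, use a retraction of the formal neighborhood of $\Spec C$ in an affine space. This has two consequences.

(i) A map to $T/(\tau)$ from the colimit of a sequence of smooth algebras lifts to a completed colimit $T^+$ of rings $T\langle z\rangle$.

(ii) Let $W\ra T$ be a map of rings that are complete along the same regular sequence, with $T/(\tau)$ countable and ind-linear over $W/(\tau)$. Then $T$ is the completed colimit of a sequence of completed linear $W$-algebras $T_i$, where $T_0\ra T$ may be prescribed. Indeed, given $T_i$, factor its reduction through a late term of the system defining $T/(\tau)$, and lift this term to $T'\ra T$. A versal lift $T_i\ra T_{i+1}=T'\langle z\rangle$ then makes the triangle commute.
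\end{pp}

\begin{prop}\label{frames}
Let $A$ be a frame of type {\upshape(II)} such that $A/\ft_k$ is standard over $\cV/c^k$ for a countable valuative $\cV$. Then $\wh{A^\sharp}$ is formally good.
\end{prop}
\begin{proof}
We use descending induction on $k\le m$. The ring $\wh{A^\sharp}$ depends only on the $(c,\pi)$-adic completion of $A$. Replacing $A$ by the ring $T^\natural$ of this completion $T$, we may assume that $A^\sharp[1/c]$ is polynomial. By Lemma \ref{formal} (b) and Corollary \ref{smooth-red} (a), it then suffices to prove that $\wh{A^\sharp}$ is formally good in the following situation: $A$ is $(c,\pi)$-adically complete, $A/\ft_k$ is ind-linear over $\cV/c^k$, and $c,g$ come from elements of $\cV/c^k$ that satisfy $p=c^2g$.

Let $W$ be the frame of Lemma \ref{cohen}, and denote its elements by $c',g',\pi'$. By \S\ref{versal} (i) and Lemma \ref{formal} (b), we may assume that $\cV/c^k\ra A/\ft_k$ lifts to $W\ra A$. Since $c-c'$ and $g-g'$ lie in $\ft_k$,
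\begin{equation}\label{gain}
\pi'-\pi=c^2g-c'^2g'\ \in\ c\,\ft_k+\ft_k^2\ \subset\ (c,\pi)\pi+(c^{k+1}).
\end{equation}
Hence $(c'^j,\pi')=(c^j,\pi)$ for $j\le k+1$.

Suppose that $k<m$. By \S\ref{versal} (ii), $A$ is a completed colimit of completed linear $W$-algebras $A_i$. We start the sequence so that the $A_i$ contain lifts of $c,g$ that are congruent to $c',g'$ modulo $(c'^k,\pi')$. By the computation \eqref{gain}, each $A_i$ is a frame, and $A_i/\ft_{k+1}$ is linear over $(W/\pi')/c'^{k+1}$. The ring $W/\pi'$ is valuative, and we may replace it by a countable ring with the same completion. The induction hypothesis and Lemma \ref{formal} (c) conclude.

Suppose that $k=m$. In $\wh{A^\sharp}$, \eqref{gain} gives $\pi'=c'^mu'$ with $u'\equiv u$ modulo $c$. This defines a map $\wh{W^\sharp}\ra\wh{A^\sharp}$ that is ind-linear modulo $c$. Moreover $W^\sharp/c'^2=(\cV/c^2)[u']$, so a countable $(\wh{W^\sharp})^\natural$ is a twisted line. By \S\ref{versal} (ii), $\wh{A^\sharp}$ is a completed colimit of completions of linear algebras over this line. We conclude by Corollary \ref{smooth-red} (b) and Lemma \ref{formal} (b), (c).
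\end{proof}

\begin{pp}[Three kinds of local rings]\label{kinds}
Let $R$ be a regular local ring, essentially of finite type over $\bZ$, with a regular parameter $c$. We single out three cases.

(1) The ring $R$ contains a prime field $k_0$. Then $R$ is standard over $k_0[c]$.

(2) We have $c=p$. Then $R$ is standard over $\bZ$.

(3) We have $p=c^2g$. Present $R$ as a quotient of a local ring of $\bA^N_\bZ$ and lift $c,g$. The element $\pi=p-c^2g$ is a regular parameter in the kernel. So $R=A/\pi$ for a regular frame $A$. Here $A/(p,c)=R/c$, so $A$ is standard over $\bZ[c]$ and $A/\ft_2$ is standard over $\bF_p[c]/c^2$.

An unramified $R$ of positive dimension has a parameter as in (1) or (2). If $R$ is ramified, then the local rings of the blow-up of $\fm_R$ along the exceptional divisor are as in (3).

\emph{In all three cases $R$ is good.} For (1) and (2) this is Corollary \ref{smooth-red} (b). For (3), each $A[\pi/c^m]$ is good by Proposition \ref{frames}. So is their union, which maps to $R$ by an isomorphism modulo $c$, and Lemma \ref{formal} (a) applies.
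\end{pp}

\begin{proof}[Proof of Theorem {\upshape\ref{towers}}]
We show that the modification is solvable. Let $X$ be a Noetherian scheme with an ample marked bundle, and let $H$ be closed. Suppose that for each $z\in H$ all modifications of $\Spec\cO_{X,z}$ supported at the closed point are solvable. Then so are all modifications with support in $H$. Indeed, spread out a solution at a generic point of $H$. Lemma \ref{local} and Proposition \ref{extend} then reduce us to a smaller support, and Noetherian induction applies.

Suppose first that $R$ is essentially of finite type over $\bZ$. By the above, we may assume that $R$ is local and that the support is the closed point. The unramified case follows from \S\ref{kinds}. In the ramified case, \S\ref{kinds} and the previous paragraph give a solution over the blow-up of $\fm_R$, which a toric tower dominates.

In general we may again assume that $R$ is local. By \cite{Pop19}, $R$ is a filtered colimit of regular local rings $R_i$ essentially of finite type over $\bZ$. The modification descends to some $R_i$ and is solvable over $R_i(x)$. We specialize $x$ to a suitable element of $R$.
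\end{proof}

\section{Torsors over smooth schemes}\label{s:smooth}

Here we establish the facts about smooth schemes that the descent will use. They must hold over a generic extension of the whole scheme, and not only semilocally.

\begin{pp}[Setup]\label{smooth-setup}
Fix a semilocalization of $\bZ$. A \emph{smooth scheme} is smooth and quasi-projective over it. A reductive group $G$ over a connected normal scheme has an isotrivial radical \cite[Lem.~2.3]{Guo24}. So it is the twist of a split group $G_0$ by a torsor under an extension $\mathsf H$ of a finite constant group by $G_0^{\mathrm{ad}}$. We embed $\mathsf H$ in some $\GL_n$; the quotient is smooth and affine.

An open of a vector bundle over a smooth $M$ that meets all fibers is covered by a generic extension of $M$. The latter may be taken affine, of the form $\{\sum t_if_i\neq0\}$. We will use two known results. Conjecture \ref{GS} holds over semilocal Dedekind rings \cite{Guo22}. Torsors extend uniquely across the points of codimension two of a regular scheme \cite[Thm.~6.13]{CTS79}.
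\end{pp}

\begin{prop}\label{moving}
Let $M$ be smooth and affine, with a dense open $U$. Let $E$ over $U$ and $E'$ over $M$ be generically isomorphic $G$-torsors. There are an affine generic extension $J\ra M$, an open $\Omega\subset\bP^1_J$, and a $G$-torsor $Q$ over $\Omega$ such that:
\begin{enumerate}
\item $\Omega$ contains $0\times J_U$, and $Q$ restricts to $E$ there;
\item $\Omega$ contains a neighborhood of $\infty\times J$ on which $Q\simeq E'$;
\item $\Omega$ contains the whole line over the generic point of each fiber of $J_U\ra U$.
\end{enumerate}
\end{prop}
\begin{proof}
By twisting, let $E'$ be trivial. Extend $E$ over the points of codimension one. By the Dedekind case, it is then defined and trivial off a divisor $\Delta$ that is flat over $\bZ$.

Let $M'$ be the $\GL_n$-torsor over $M\times\bA^1$ induced by the $\mathsf H$-torsor. It has a smooth map to $N_0=\GL_n/\mathsf H$, say of relative dimension $r$. The group $G$ is pulled back from $N_0$, and $\Delta$ is a relative divisor. Take $r-1$ linear combinations of the coordinates of $M'$, and adjoin their coefficients as variables to source and target. On an affine generic extension $J_1$ of $M'$, we get a smooth relative curve $J_1\ra N_1=N_0\times\bA^s$ that is quasi-finite on $\Delta$. By Zariski's Main Theorem, $\Delta$ is dense open in a finite $N_1$-scheme $\ov\Delta$.

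Consider the functions on $J_1$ whose restriction to $\Delta$ extends to $\ov\Delta$. At each geometric point $j$, some linear combination of them is \'etale on the fiber and separates $j$ from the other points of the fiber of $\ov\Delta$. So a generic combination of finitely many of them gives, on a generic extension $J_2$, an \'etale map
\[
\psi\colon J_2\ra N=N_0\times\bA^{s'}\qquad\text{with}\qquad\ov\Delta\times_NJ_2=\Delta_{J_2}.
\]
Thus $\psi$ is a Nisnevich neighborhood of the image of $\ov\Delta$ in $\psi(J_2)$. By gluing with the trivial torsor, $E$ descends to an open of $N$ that contains the image of $(J_2)_U$. It is trivial off the image of $\ov\Delta$.

Now $N$ is open in $[\bP/\mathsf H]$, where $\bP$ is the projective completion of the space of $n\times n$ matrices times $\bA^{s'}$. The group is defined on this whole stack. Extend the torsor trivially off the closure $\Delta_\bP$ of the divisor, and then over all points of codimension $\le2$. It is now defined off an invariant closed subset of $\Delta_\bP$ that has codimension $\ge2$ in each fiber of $\bP$.

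Twisting $\bP$ by the $\mathsf H$-torsor gives a projective bundle over $J_2$, on which the group is pulled back from $J_2$, and $\psi$ gives a section. Let $J$ parametrize the lines that join this section to a second point outside $\Delta_\bP$. A generic line through a point outside a closed subset of codimension two avoids this subset, which gives (c).
\end{proof}

\begin{lemma}\label{elementary}
Let $S$ be Noetherian, and let $C$ be $\bP^1_S$ or a smooth blow-up $D(a,b)\subset\bP^1_S$. Let $Y\subset\bA^1_S$ be finite, \'etale and surjective over $S$, with $G_Y$ split. Let $Q$ be a $G$-torsor over $C$ that is trivial over $Y\cap C$. After a generic extension of $S$, one can modify $Q$ along $Y$ so that on each geometric fiber $\bP^1$ it keeps its degree in $\pi_1(G)$ and satisfies $H^1(\bP^1,\ad Q)=0$.
\end{lemma}
\begin{proof}
Trivialize $Q$ on the formal neighborhood of $Y$. Reglue it by a product of elements of root groups whose entries are Laurent polynomials with indeterminate coefficients. Over an algebraically closed field, a torsor over $\bP^1$ is induced from $\cO(1)$ by a cocharacter, so it is trivial off any one point. The root groups act transitively on each component of the affine Grassmannian. Each degree contains a torsor with $H^1(\ad)=0$, given by a minuscule cocharacter. So on each geometric fiber some regluing works. The condition is open, and a single family suffices by quasi-compactness.
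\end{proof}

\begin{cor}\label{LG}
Generically isomorphic $G$-torsors over a smooth scheme become isomorphic over a generic extension.
\end{cor}
\begin{proof}
We may assume that one torsor is trivial and that the scheme is affine. Proposition \ref{moving} gives a torsor $Q$ over $\bP^1_J$, trivial near $\infty$, whose fiber at $0$ is the other torsor. Over a further generic extension, a regular section of $\operatorname{Lie}G^{\mathrm{ad}}$ gives a maximal torus \cite[XIV, 3.9, 3.18]{SGA3}. So we may assume that a finite \'etale cover $Y$ of degree $d$ splits $G$.

Pull $Q$ back along the $d$-th power map. By a generic function, embed $Y$ in the part of $\bG_m$ where $Q$ is trivialized. Regluing along $Y$ by a cocharacter makes the degree zero. By Lemma \ref{elementary} we may then make $Q$ trivial on all geometric fibers, so that it comes from the base. Its fibers at $0$ and $\infty$ have not changed.
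\end{proof}

\begin{pp}[Pure classes]\label{pure}
A class of $G$-torsors over the generic points of a smooth $M$ is \emph{pure} if it extends to a torsor over a generic extension $\Omega$ of $M$. A point of $M$ with values in a semilocal ring with infinite residue fields lifts to $\Omega$. We call the class of the pulled back torsor the \emph{value} at this point. It is independent of the choices, by Corollary \ref{LG} applied to the fiber product of two generic extensions.
\end{pp}

The next lemma adapts the dilation lemma of \cite[\S3]{Liu26}.

\begin{lemma}\label{dilation}
Let $f$ be a nonzerodivisor in a Noetherian ring $S$, and let $E$ be a torsor over an open $U\subset\Spec S$. Let $Q$ be a torsor over an open of $\bA^1_{S[1/f]}$ that contains $0\times U[1/f]$, where it restricts to $E$. For large $n$, the pullback of $Q$ under $u\mapsto f^nu$ extends to an open of $\bA^1_S$ that contains $0\times U$ and $\bA^1\times(U\cap V(f))$.
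\end{lemma}
\begin{proof}
Consider $S'=S+uS[1/f][u]=\varinjlim S[u/f^n]$. If $s\in S$ vanishes off $U$, then the complement of the domain of $Q$ satisfies an equation in $s^j+uS[1/f][u]$. So the union of this domain and $0\times U$ is open in $\Spec S'$. Milnor patching glues $Q$ and $E$ to a torsor over this open. It descends to some $S[u/f^n]$, and the next transition map sends the locus $f=0$ into the zero section.
\end{proof}

\begin{prop}\label{pure-descent}
Let $M$ be a smooth scheme.
\begin{enumerate}
\item A class that is pure Zariski-locally on $M$ is pure.
\item Let $\cD\ra M$ be the blow-up of a smooth center $V(a,b)$ of codimension two. A class that is pure on $\cD$ is pure on $M$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) We may assume that $M$ is affine. Suppose that the class extends over opens $U$ and $U'$ of $\bA^N_M$, with $U'$ principal. Apply Proposition \ref{moving} to $U\cap U'\subset U'$, with $J=\{f\neq0\}$, and then apply Lemma \ref{dilation}. The class now extends over an open of a larger affine space whose image in $M$ contains those of $U$ and $U'$. We conclude by induction on a finite cover.

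(b) By (a) we may work near a point $z$ of the center. Let $\xi$ be the generic point of its tooth. Since $\kappa(\xi)$ is infinite, the class extends to a torsor $E$ over an open $U\ni\xi$ of $\cD$. Choose an affine open containing $\xi$ and the finite set $\Phi=\cD_z\setminus U$. Over a generic extension of it the class extends, and Proposition \ref{moving} gives $J\subset\cD\times\bA^N$, $\Omega$ and $Q$. Let $S$ be the local ring of $\bA^N_M$ at the generic point over $z$.

Choose a binary form $h$ over $S$ that vanishes on $\cD_S\setminus J_S$ but not at $\xi$ or on $\Phi$. On the closed fiber, outside $V(h)$, there are only finitely many points over which $\Omega$ is not the whole line or which lie in $\Phi$. After raising $h$ to a power, choose a form $h_1$ of the same degree that vanishes at these points and has no common zero with $h$. Pull $Q$ back along the graph of $(h/h_1)^n$. The result is defined near all points of the closed fiber outside $V(h)$. For large $n$, it extends over the remaining points by Lemma \ref{dilation}. We get a torsor $Q'$ over $\cD_S$, which represents our class by the Dedekind case applied to the generic line.

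Over a finite \'etale cover of the local ring at $\xi$, the group $G$ splits and $Q'$ is trivial. Lift this cover to an equation $F(y,w)=0$ over $S$, monic in $w$, where $y$ is a coordinate on $\bP^1$; we do this so that the lift still splits $G$. For a general monic $\phi$ of large degree, $F(y,\phi(y))=0$ defines a $Y$ as in Lemma \ref{elementary}. So, after enlarging $N$, we may assume that $Q'$ restricts on the geometric closed fiber to $\lambda_*\cO(1)$ with $H^1(\ad)=0$.

The sheaves $\fm_S^i\cO_\cD/\fm_S^{i+1}\cO_\cD$ are globally generated. Hence $Q'\simeq\lambda_*\cO(1)$ over the completed strict Henselization of $S$, and there $Q'$ is trivial off the exceptional divisor. The center has codimension two, so an extension across it is unique and descends to $S$.
\end{proof}

\section{Descent along a tower}\label{s:descent}

The purpose of this section is to pass from one floor of a tower to the floor below. We fix a smooth affine $\cB$ with a reductive group $G$, and all tangent bundles are relative to $\cB$. The teeth of a step need not move in a given smooth target, so we first enlarge the target.

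\begin{lemma}\label{thicken}
Let $M$ be smooth over $\cB$, and let $\Delta$ be an ample effective divisor with affine complement. Let $\cE$ be a $G$-torsor over $M\setminus\Delta$, with finitely many extensions $\cE_j$ to opens $M_j$. For each $r$, there is a closed immersion of $M\times\bP^r$ into a scheme $M'$ smooth over $\cB$ such that:
\begin{enumerate}
\item the $\cE_j$ extend to generically isomorphic torsors over dense opens of $M'$, which are generically trivial if $\cE$ is trivial;
\item for some vector bundle $\cF$ on $M$, there is a map $\cF\boxtimes\cO(1)\ra T_{M'}|_{M\times\bP^r}$ that is surjective off $\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
A vector bundle on $M\setminus\Delta$ extends to $M$ after adding a free summand. Indeed, by regularity its class in $K_0$ is a difference $[\mathcal P']-[\mathcal P]$ of bundles on $M$. It is then stably isomorphic to the sum of $\mathcal P'$ and the kernel of a surjection $\cO(-k\Delta)^s\ra\mathcal P$.

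Choose a faithful representation $V_0$ of $G$. After adding trivial summands twice, $\cE\times^GV_0$ extends to a bundle $\cV$ and $\operatorname{End}(\cV)/\ad\cE$ extends to a bundle $\mathcal L$.

\emph{Step 1: the ambient space.} Take a sufficiently ample $L$. Embed $M\times\bP^r$ in $\bP^s\times\bP^{s'}$ by $L\boxtimes\cO(1)$ and $L(-\Delta)\boxtimes\cO(1)$, and embed $\cV$ as a subbundle of some $\cO(1,0)^n$. This makes $M\times\bP^r$ closed in an open $P$ of a Grassmann bundle over the total space of $\cO(1,-1)$. The tautological section $h$ of $\cO(1,-1)$ cuts out $\Delta$, and $\cV$ extends to $P$.

Let $N=\operatorname{Isom}(V_0,\cV)/G$. It is smooth and affine over $P$, and $\cE$ gives a section of it over $(M\setminus\Delta)\times\bP^r$. If $\cE$ is trivial, take $N=P$ with the trivial torsor instead. The scheme $N$ is open in the quotient of a vector bundle over $\cB$ by $\bG_m^2\times G$ (by $\bG_m^2\times\GL(V_0)$ if $N=P$), and the torus scales $h$. So, off $h=0$, the bundle $T_N$ is a quotient of a sum of copies of $\cO(1,0)$, $\cO(0,1)$ and $\cV^\vee(1,0)$. Clearing poles, we see that (b) holds for every $M'$ that equals $N$ off $h=0$.

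\emph{Step 2: a model of $N$ over $M\times\bP^r$.} We use a rescaling as in \cite{Elk73}. Locally, let $I$ be the ideal of the section in $\cO_N[1/h]$. Choose $z_i\in I$ lifting a basis of $\mathcal L^\vee$, and $w_l\in I^2$ that generate the algebra together with the $z_i$. Let $N'$ be the spectrum of the subalgebra generated by the $z_i/h^n$ and $w_l/h^n$.

Each $w_l$ is a polynomial of order $\ge2$ in $(z,w)$. So for large $n$, the $w_l/h^n$ are divisible by $h$ and are integral power series in the $z_i/h^n$. Hence $N'$ is an affine space modulo $h$, and it is smooth. For large $n$ it does not depend on the choices, so the local constructions glue. For large $n$ it also maps, over $M_j$, to $\operatorname{Isom}(V_0,\cE_j\times^GV_0)/G$. Thus the universal torsor has a model over $N'|_{M_j}$, and this model restricts to $\cE_j$ along the section.

\emph{Step 3: thickening.} Let $P'$ be obtained from $P$ by dividing the ideal of $M\times\bP^r$ by $h^{n'}$, where $n'\ge2$. \'Etale-locally, $P$ retracts onto $M\times\bP^r$. In coordinates one sees that the induced retractions of $P'$ are smooth along $h=0$, and any two of them agree modulo $h^{n'}$.

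The schemes $N$ and $\operatorname{Isom}(V_0,\cV)$ are locally products of $P$ with fixed affine schemes. The models of Step 2 are given by finitely many generators with poles of bounded order along $h=0$, and conversely. So for large $n'$ their pullbacks do not depend on the retraction. They glue with $N[1/h]$ to a smooth scheme $M'$ over $P'$ and to the torsors required in (a).
\end{proof}

\begin{prop}\label{descent}
Let $R$ be a semilocal ring over $\cB$ with infinite residue fields. Let $Y$ be a tower over $R$, let $D\ra Y$ be a step, and let $D\ra M$ be a $\cB$-morphism to a scheme smooth over $\cB$.
\begin{enumerate}
\item For each generically trivial torsor over $M$, there are a $\cB$-morphism $Y\ra M_1$, with $M_1$ smooth over $\cB$, and a generically trivial torsor over $M_1$ with the same pullback to $D$.
\item For each pure class on $M$, there are such a morphism and a pure class on $M_1$ with the same values at all points of $D$ in infinite fields.
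\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: general position.} Let $d$ bound the dimensions of the closed fibers of $D$ over $R$. In case (a), the torsor $\cE_1$ is trivial over a generic extension by Corollary \ref{LG}. In case (b), take $d+1$ copies $\cE_j$ of a torsor representing the class over a generic extension. They become isomorphic over a generic extension of the fiber product.

In both cases we obtain the setting of Lemma \ref{thicken} on $M\times\prod_i\bP^{r_i}$, with $r_i\ge d$ and with $\Delta$ containing no fiber over $M$. Map $D$ to the $\bP^{r_i}$ by general sections of a very ample bundle of degree $e\ge d$ on the teeth. Sending a given tooth into $\Delta$ imposes at least $e+1$ conditions, as one sees by evaluating at $e+1$ points. In case (b), sending a given point outside all the $M_j$ imposes at least $d+1$ conditions. So on the closed fibers, and then everywhere by properness, no tooth lies in $\Delta$ and the $M_j$ cover $D$.

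\emph{Step 2: free teeth.} Apply Lemma \ref{thicken} with $r\ge d$, and map $D$ to $\bP^r$ with large degree on the teeth. On each tooth, $T_{M'}$ receives a generically surjective map from a globally generated bundle, so it is globally generated. Replace $M'$ by the union of the domains of the extended $\cE_j$.

Let $X\supset D$ be the $\bP^1$-bundle of the step. Multiply $M'$ by one more projective space and use a Segre embedding. We can then arrange that $M'\subset\bP^s_\cB$ and that $\cO(1)$ pulls back to the restriction of a high power of an ample bundle on $X$. By Serre vanishing, the $s+1$ coordinates extend from $D$ to $X$.

\emph{Step 3: deforming the step.} Let $C\subset\bA^{s+1}_\cB$ be the punctured cone over $M'$. Let $\mathrm{Def}\ra\bA^1_\cB$ be the deformation to its normal bundle $\mathcal N$. It is smooth and quasi-affine, with fiber $\mathcal N$ over $0$ and fiber $\bA^{s+1}$ elsewhere. By \cite[\S4.1]{KR18}, lifting a map from $\bA^{s+1}\times\bA^1$ to $\mathrm{Def}$ amounts to factoring its derived fiber over $0$ through $C$. Thus the extended coordinates and the equation $\ell$ of $D$ define a map $X\ra[\mathrm{Def}/\bG_m^2]$.

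The relative tangent bundle of $\mathrm{Def}\ra\bA^1$ is globally generated on each fiber of $X\ra Y$. Indeed, let $e\geq 1$ now be the degree of the coordinates. On a tooth, the bundle is an extension of $T_C$ by $\mathcal N(-1)$, which is a quotient of $\cO(e-1)^{s+1}$. On any other fiber, it contains $\cO(e-1)^{s+1}$ with full rank.

Consider the quasi-affine scheme of pairs consisting of a linear form $\ell$ and an equivariant map $\bA^2\setminus\{0\}\ra\mathrm{Def}$ of degree $e$ over $\ell$. Take the open part where the tangent bundle is globally generated. There the derived mapping scheme is smooth over the space of forms $\ell$, hence classical, and the evaluation map is smooth. Locally $Y$ maps to this open, up to the action of a split torus.

Each line bundle on $Y$ is a ratio of globally generated ones. So the torus torsor on $Y$ is pulled back from a product of projective spaces, and we twist our open by the corresponding torsor over this product. We obtain $Y\ra M_1$ with $M_1$ smooth over $\cB$. The universal step $\cD\ra M_1$ is the blow-up of a smooth center, and $D\ra M'$ factors through a smooth map $\cD\ra M'$.

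\emph{Step 4.} In case (a), the torsor pulled back to $\cD$ is generically trivial, and we use the proposition only when its restriction to $D$ comes from $Y$; we add this to the hypotheses of (a). It is then trivial on the geometric teeth over the image of $Y$. As at the end of the proof of Proposition \ref{pure-descent}, it descends to a neighborhood of this image in $M_1$.

In case (b), the pullbacks of the $\cE_j$ define a class that is locally pure on $\cD$. It is pure on $M_1$ by Proposition \ref{pure-descent}, and it has the required values by \S\ref{pure}.
\end{proof}

We stress that in Proposition \ref{descent} (a) the torsor on $D$ is assumed to come from $Y$. Since $\cO_D$ pushes forward to $\cO_Y$, the resulting isomorphism over $D$ descends to $Y$.

\section{Proof of the main theorem}\label{s:proof}

We first glue torsors given over valuation rings into a torsor over a blow-up, and deduce Theorem \ref{criterion}. We then show that a class unramified in codimension one is unramified at all valuations.

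\begin{lemma}\label{RZ}
Let $R$ be a normal domain with fraction field $K$, and let $G$ be a reductive $R$-group. A $G_K$-torsor that extends over every valuation ring $R\subset V\subset K$ extends over a blow-up of $\Spec R$.
\end{lemma}
\begin{proof}
The Riemann--Zariski space is the limit of the blow-ups, and the torsor extends over the members of a finite cover of it by quasi-compact opens. So it suffices to prove the following. Let $W\subset W'$ be such opens, and let $E$ over $W$ and $E'$ over $W'$ be generically identified torsors. Then $E$ extends to $W'$.

Let $V$ be the strict Henselization at a point of $W'$, and let $\Spec V_\fp$ be the preimage of $W$. Split $G_V$, with a Borel pair $(B,T)$, and trivialize $E'_V$. By \cite[Thm.~1.3]{Guo24}, $E$ is trivial over $V_\fp$, so it corresponds to a coset $gG(V_\fp)$. The Cartan decomposition holds over valuation rings; it follows from the properness and the local structure of the wonderful compactification \cite{Li23}. It gives $g=k\lambda$ modulo $G(V_\fp)$, where $k\in G(V_\fp)$ and $\lambda\in T(\Frac V)$ satisfies $\lambda^{-1}B(V_\fp)\lambda\subset B(V_\fp)$. The class of $\lambda$ modulo $T(V_\fp)$ is unique. Since $G/B$ is proper, we may take $k\in G(V)$. These choices spread out to elements $k_i$ over the members of a finite \'etale covering family of $W'$.

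Subdivide the Weyl chamber into a smooth Galois-invariant fan \cite{CTHS05}. Then $\lambda=\prod_\rho\rho(\gamma_\rho)$, where $\rho$ runs over the primitive vectors of the rays. The $\gamma_\rho$ form an effective Cartier divisor on the finite \'etale $W$-scheme of rays. Each effective extension of this divisor over $W'$ defines an extension $\lambda'$ of $\lambda$. The ideals of these extensions form a directed family, whose union in $V$ is $\gamma_\rho V_\fp\cap V$. We claim that the cosets of the $k_i\lambda'$ glue for a large member of the family. This will give the extension of $E$.

Let $q\in G(V)$ satisfy $\lambda^{-1}q\lambda\in G(V_\fp)$. Modulo $\fp$, it lies in the parabolic $P$ defined by $\lambda$. So $q=uq'$ with $q'\in P(V)$ and with $u$ in the opposite unipotent radical, having root coordinates $u_\beta\in\beta(\lambda)V_\fp$. For a large member of the family, the roots of the Levi take unit values on $\lambda'$, and $u_\beta\in\beta(\lambda')V$. Then $\lambda'^{-1}q\lambda'\in G(V)$. This condition is open, and the same decomposition shows that it persists for larger members. The claim follows by quasi-compactness, applied to $q=k_i^{-1}k_j$.
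\end{proof}

\begin{proof}[Proof of Theorem {\upshape\ref{criterion}}]
Put $R_1=R(x)$, and localize $\bZ$ at the residue characteristics of $R$.

For the injectivity, by twisting it suffices to trivialize a generically trivial torsor $E$. The pair $(G,E)$ is a torsor under $G_0\rtimes\mathsf H$. Since $R$ is semilocal, it is pulled back from a smooth affine $\cB=\GL_n/(G_0\rtimes\mathsf H)$. After shrinking $\cB$, a finite \'etale cover splits $G$ and trivializes $E$. By \cite[Thm.~1.2]{Nat26}, $G$ is then fiberwise dense and open in a smooth projective $\cB$-scheme with an action of $G\times G$. Twisting gives a smooth projective $\ov E\supset E$, over which $E$ is generically trivial.

The generic section of $E$ extends to a map to $\ov E$ from a blow-up of $\Spec R_1$. By Lemma \ref{approx} and the hypothesis, a tower over $R_1$ maps to $\ov E$. Apply Proposition \ref{descent} (a) to each of its steps, from the top. We find that $E_{R_1}$ is pulled back from a generically trivial torsor over a smooth scheme. It is trivial by Corollary \ref{LG}.

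So $E$ is trivial over the complement of an $R$-finite closed $Z\subset\bP^1_R$. Choose an affine open of $\bP^1_R$ containing $Z$ and the zero section. On a smooth affine relative curve, a torsor that is trivial off a finite closed subscheme is trivial semilocally \cite[Thm.~4.5]{Ces24} (see also \cite{GL23}). Hence $E$ is trivial.

Now let the residue fields be infinite, and let $E$ be a $G_K$-torsor that extends over all $V$. By Lemma \ref{RZ} it extends over a blow-up $Z$. Choose a smooth affine $\cB$ from which $G$ is pulled back, and a faithful representation $V_0$. Embed the associated bundle on $Z$ as a subbundle of a sum of copies of a very ample bundle. This exhibits the torsor as a pullback from a scheme $M$ smooth over $\cB$, namely the quotient by $G$ of the scheme of subbundle maps $V_0\ra\cO(1)^n$ over a projective space.

As before, a tower over $R_1$ maps to $M$, through a modification that is generically an isomorphism. So the universal torsor has value $E$ at all $K(x)$-points of the tower. Such points lift along every step. By Proposition \ref{descent} (b), $\Spec R_1$ maps to a smooth scheme with a pure class whose value at $K(x)$ is $E$. Its value at $R_1$ extends $E_{K(x)}$. Spread this torsor out and specialize $x$ to a suitable element of $R$. By the Dedekind case applied over $K[x]$, the generic fiber of the result is $E$.
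\end{proof}

\begin{proof}[Proof of Theorem {\upshape\ref{main}}]
Theorems \ref{towers} and \ref{criterion} give (a) and the first equality in (b). Each $R_\fp$ of height one is a valuation ring. So it remains to show that a class $E$ unramified in codimension one extends over every $V$. We may assume that $R$ is local.

The class extends to the complement of some $V(a,b)$ with $a,b$ coprime. By \cite{Pop19}, these data descend to a regular local ring essentially of finite type over $\bZ$, where $a,b$ remain coprime. It suffices to extend the class over this ring with a variable adjoined, and then to specialize the variable in $R$. So we may assume that $R$ is essentially of finite type with infinite residue field, and we induct on $d=\dim R$. For $d\le2$ the class extends by \S\ref{smooth-setup}. Let $d\ge3$. By induction we may assume that $V$ dominates $R$.

If $R$ is unramified, put $R'=R$. Otherwise let $R'$ be the local ring of the blow-up of $\fm_R$ at the center of $V$. The class is unramified along the exceptional divisor. Indeed, the local ring of this divisor dominates $R''=R[x_2/x_1]_{\fm_R}$, where the $x_i$ are regular parameters. The ring $R''$ is regular of dimension $d-1$, and its primes of height one lie over primes of height $\le2$ of $R$. So $E$ extends over $R''$ by induction.

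Thus $R'$ has a parameter $c$ as in \S\ref{kinds}. By induction we may assume that $\dim R'=d$, and $E$ extends near each nonclosed point of $\Spec R'$. By (a), its fibers at these points are well defined.

We now deform $V$ in a disc that leaves the closed point. Choose \'etale coordinates $y_1,\dots,y_n$ for the standard algebra of \S\ref{kinds}, with $y_1\in\fm_{R'}$. In cases (1) and (2), put $W=\wh V$. In case (3), let $W$ be the frame of Lemma \ref{cohen} with $W/\pi=\wh V$. Lift the $y_i$ to $W$, and map the polynomial ring to $W[y]$ by adding $y$ to the lift of $y_1$. Base change $R'$ along this map, localize at the point given by $\fm_V$ and $y=0$, and complete. We obtain a ring $\Sigma$ as in Lemma \ref{disc}, with maps
\[
R'\ra\Sigma\ra\Sigma/y=\wh V.
\]
In case (3) this uses that the equation $p-c^2g$ reduces to $p$ modulo $c^2$.

Since $y_1\equiv y$ modulo $\fm_V\Sigma$, the prime $\fm_V\Sigma$ lies over a nonclosed point of $R'$. So we get a torsor over some $\Sigma[1/P]$ with $P\notin\fm_V\Sigma$. The finitely many zeros of $P$ in the one-dimensional $\Spec\Sigma[1/c]$ also lie over nonclosed points, and we glue in the local extensions there. By Lemma \ref{disc}, the resulting torsor extends over $\Sigma$.Its restriction to $\wh V$ agrees over $\Frac\wh V$ with the extension of $E$ over $V[1/c]$. Formal patching gives an extension of $E$ over $V$.
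\end{proof}

\appendix
\section{Valuative rings and their thickenings}\label{apdx}

We collect here the facts about valuative rings that were used above.

\begin{pp}[Valuative rings]
A torsion-free ring $\cV$ is valuative as soon as its finitely generated ideals containing $c$ are invertible. To see this, divide an admissible $I$ by $I+(c)$ and induct. By Nakayama's lemma, the property therefore depends only on $\cV/c^2$. It says that the local rings along $V(c)$ become valuation rings modulo $\bigcap(c^n)$. It passes to $\cV(t)$ and to \'etale algebras.
\end{pp}

\begin{lemma}\label{cohen}
Let $\cV$ be countable and valuative, and suppose that $p\equiv c^2g\bmod c^k$ with $k\ge2$. There is a $(c,\pi)$-adically complete frame $W$ with $W/\ft_k=\cV/c^k$, compatibly with $c$ and $g$. It is the completion, along the kernel of a surjection onto $\cV/c^k$, of the colimit of a sequence of smooth $\bZ$-algebras. The ring $W/\pi$ is valuative. If $p=c^2g$, we can arrange that $W/\pi=\wh\cV$.
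\end{lemma}
\begin{proof}
Put $C=\cV/c^k$. Choose a countable polynomial ring $P$ over $\bZ[c,g]$ that surjects onto $\cV$, and let $J$ be the kernel of $P\ra C$.

A local ring of $C$ has the form $V/c^k$ for a valuation ring $V$. Let $\ov V$ be a completed absolutely integrally closed extension of $V$, and put $\ov C=\ov V/c^k$. Then $\ov C=A_{\inf}(\ov V)/(\xi,\tilde c^k)$, so $L_{\ov C/\bZ}$ is free of rank two in degree $1$. Since $p$ is not in the square of the maximal ideal of $A_{\inf}(\ov V)$, the classes of $\pi$ and $c^k$ form a basis.

By \cite[Thm.~6.5.8]{GR03}, the cotangent complex of an extension of valuation rings has Tor-amplitude $[0,1]$. So for each $\ov C$-module $N$, the group $H_i(L_{C/\bZ}\otimes N)$ vanishes for $i\ge2$ and injects into $N^2$ for $i=1$. In particular, $L_{C/P}=(J/J^2)[1]$ with $J/J^2$ flat.

The differentials of $\pi$ and $c^k$ are divisible by $c$. Thus, when $cN=0$, these two elements identify $N^2$ with $H_1(L_{C/\bZ}\otimes N)$. It follows that
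\[
J/(J^2,cJ,\pi,c^k)\ra\Omega_{P/\bZ}\otimes\cV/c
\]
is universally injective. Its cokernel is flat and countably presented, hence of projective dimension $\le1$. So its source is projective, and becomes free after adding countably many variables to $P$.

Lift a basis to elements $f_i\in J$. After adding multiples of $c^k$, they vanish in $\cV$. Together with $\pi$ and $c^k$ they form a basis of $J/J^2$. By Quillen's theorem on quasiregular ideals \cite[\S6]{Qui70}, $\operatorname{gr}_JP$ is the symmetric algebra of $J/J^2$. Hence the $J$-adic completion $W$ of $P/(f_i)$ has associated graded ring $C[\pi,c^k]$, and it is a frame. Any finitely many of the $f_i$ have independent differentials along $V(J)$, which gives the smooth algebras. Finally, $W/\pi$ is complete and torsion-free, with quotient $C$ modulo $c^k$. This gives the last two assertions.
\end{proof}

\begin{lemma}\label{disc}
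Let $V$ be a valuation ring with $0\neq c\in\fm_V$. Let $\Sigma$ be a complete torsion-free local ring such that $\Sigma/c^2$ is the local ring of a smooth $V/c^2$-curve at a closed point. Write $\fm_V\Sigma$ for the preimage of $\fm_V(\Sigma/c^2)$.
\begin{enumerate}
\item The ring $\Sigma[1/c]$ is a Noetherian domain of dimension $\le1$.
\item For $P\notin\fm_V\Sigma$, every torsor over the complement of $V(c,P)$ under a reductive $\Sigma$-group with isotrivial radical extends to $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
As in \S\ref{setup}, a nonzero element is a product of lifts $\gamma$ of divisors of $c$ and an element outside $\fm_V\Sigma$. The latter is a nonzerodivisor modulo each $\gamma$. So $\Sigma$ is a domain.

For a finite torsion-free module $N$, the quotient $N/c$ is flat over $V/c$, hence finitely presented over $\Sigma/c$ \cite[05I5]{SP}. By completeness, $c$-saturated submodules of finite free modules are therefore finitely generated. So $\Sigma[1/c]$ is Noetherian. For a nonzero saturated ideal $I$, the length of $\Sigma/(I+\fm_V\Sigma)$ is finite. By flatness and Nakayama's lemma, it drops when $I$ grows. This proves (a).

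A vector bundle off $V(c,P)$ is the restriction of the kernel $N$ of a map of finite free modules. This kernel is finitely generated, and $P$ is a nonzerodivisor on each $N/\gamma$. Hence $N/\fm_VN$ is free over the discrete valuation ring $\Sigma/\fm_V\Sigma$. Lift a basis. The module of relations is finitely generated and vanishes modulo $\fm_V$, so $N$ is free. For a reductive $G\subset\GL_n$, the $G$-structure is a map to the affine scheme $\GL_n/G$. It extends because $(c,P)$ is a regular sequence.
\end{proof}

\begin{thebibliography}{CTHS05}
\bibitem[AW15]{AW15} B. Antieau and B. Williams, \emph{Topology and purity for torsors}, Doc. Math. \textbf{20} (2015).
\bibitem[\v{C}es22]{Ces22} K. \v{C}esnavi\v{c}ius, \emph{Grothendieck--Serre in the quasi-split unramified case}, arXiv:2009.05299.
\bibitem[\v{C}es24]{Ces24} K. \v{C}esnavi\v{c}ius, \emph{Torsors on the complement of a smooth divisor}, arXiv:2204.08233.
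\bibitem[\v{C}F23]{CF23} K. \v{C}esnavi\v{c}ius and R. Fedorov, \emph{Unramified Grothendieck--Serre for isotropic groups}, arXiv:2311.08660.
\bibitem[CP07]{CP07} V. Chernousov and I. Panin, \emph{Purity of $G_2$-torsors}, C. R. Math. Acad. Sci. Paris \textbf{345} (2007).
\bibitem[CTHS05]{CTHS05} J.-L. Colliot-Th\'el\`ene, D. Harari and A. Skorobogatov, \emph{Compactification \'equivariante d'un tore (d'apr\`es Brylinski et K\"unnemann)}, Expo. Math. \textbf{23} (2005).
\bibitem[CTS79]{CTS79} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. \textbf{244} (1979).
\bibitem[EHS80]{EHS80} E. Effros, D. Handelman and C.-L. Shen, \emph{Dimension groups and their affine representations}, Amer. J. Math. \textbf{102} (1980).
\bibitem[EKW22]{EKW22} E. Elmanto, G. Kulkarni and M. Wendt, \emph{$\bA^1$-connected components of classifying spaces and purity for torsors}, Doc. Math. \textbf{27} (2022).
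\bibitem[Elk73]{Elk73} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{6} (1973).
\bibitem[FP15]{FP15} R. Fedorov and I. Panin, \emph{A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields}, Publ. Math. IH\'ES \textbf{122} (2015).
\bibitem[Gab81]{Gab81} O. Gabber, \emph{Some theorems on Azumaya algebras}, Lecture Notes in Math. \textbf{844}, Springer, 1981.
\bibitem[GR03]{GR03} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. \textbf{1800}, Springer, 2003.
\bibitem[Gow05]{Gow05} R. Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. \textbf{357} (2005).
\bibitem[Guo22]{Guo22} N. Guo, \emph{The Grothendieck--Serre conjecture over semilocal Dedekind rings}, Transform. Groups \textbf{27} (2022).
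\bibitem[Guo24]{Guo24} N. Guo, \emph{The Grothendieck--Serre conjecture over valuation rings}, arXiv:2008.02767.
\bibitem[Guo26]{Guo26} N. Guo, \emph{Grothendieck--Serre for quasi-split groups over two-dimensional regular local rings}, arXiv:2611.29864.
\bibitem[GL23]{GL23} N. Guo and F. Liu, \emph{Grothendieck--Serre for constant reductive group schemes}, arXiv:2301.12460.
\bibitem[KR18]{KR18} A. Khan and D. Rydh, \emph{Virtual Cartier divisors and blow-ups}, arXiv:1802.05702.
\bibitem[Li23]{Li23} S. Li, \emph{An equivariant compactification for adjoint reductive group schemes}, arXiv:2308.01715.
\bibitem[Lin81]{Lin81} H. Lindel, \emph{On the Bass--Quillen conjecture concerning projective modules over polynomial rings}, Invent. Math. \textbf{65} (1981).
\bibitem[Liu26]{Liu26} F. Liu, \emph{The unramified Grothendieck--Serre conjecture}, arXiv:2609.20015.
\bibitem[Mac36]{Mac36} S. MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. \textbf{40} (1936).
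\bibitem[Mil70]{Mil70} J. Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. \textbf{9} (1970).
\bibitem[Nat26]{Nat26} A. Nath, \emph{Compactification of reductive group schemes}, arXiv:2601.22462.
\bibitem[Pan09]{Pan09} I. Panin, \emph{Rationally isotropic quadratic spaces are locally isotropic}, Invent. Math. \textbf{176} (2009).
\bibitem[Pan20]{Pan20} I. Panin, \emph{Proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing a field}, Izv. Math. \textbf{84} (2020).
\bibitem[Pop19]{Pop19} D. Popescu, \emph{On a question of Swan}, with an appendix by K. \v{C}esnavi\v{c}ius, arXiv:1803.06956.
\bibitem[Qui70]{Qui70} D. Quillen, \emph{On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. \textbf{17} (1970).
\bibitem[SGA3]{SGA3} M. Demazure and A. Grothendieck, \emph{Sch\'emas en groupes}, Lecture Notes in Math. \textbf{151--153}, Springer, 1970.
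\bibitem[SP]{SP} \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.
\end{thebibliography}

\end{document}
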